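# Tight approximability of inventory routing, submodular joint replenishment, and submodular facility location on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the approximability of three problems whose best known ratio was $O(\log\log n)$ and for which a constant ratio was open. For submodular joint replenishment, and for submodular facility location on trees, we give an $O(\log\log\log n)$-approximation and a matching value-oracle lower bound. For inventory routing, we prove that every constant factor is NP-hard, and that $\Theta(\log\log n)$ is optimal unless NP has zero-error quasi-polynomial-time algorithms.

## 1. Introduction

A *polymatroid* is a monotone submodular set function $f$ with $f(\emptyset)=0$. It is given by a value oracle.

In **submodular facility location (SFL)**, $n$ clients in a metric space are assigned to facilities. Each client pays the distance to its facility, and a facility serving the set $S$ costs $f(S)$, for a polymatroid $f$.

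In an **inventory problem** there are $N$ items and $T$ days, and we put $n=N+T$. Ordering a set $S$ of items on a day costs $f(S)$. A demand for an item on day $t$ must be served by an order of that item on a day $s\le t$. It then pays a holding cost that is nonincreasing in $s$. Holding costs are *linear* if this cost is $t-s$ times the size of the demand. The goal is to minimize ordering plus holding costs.

- In the **submodular joint replenishment problem (SJRP)**, $f$ is a polymatroid.
- In the **inventory routing problem (IRP)**, the items are points of a metric space, and $f(S)$ is the length of a shortest tour through $S$ and a fixed depot.

### Previous results

Svitkina and Tardos [17] gave an $O(\log n)$-approximation for SFL. Abbasi et al. [1] obtained $O(\log\log n)$. They asked for a constant factor, in particular on trees and hierarchically well-separated trees (HSTs). Elmachtoub, Natura and Neuwohner [5] recently proved an $\Omega(\log\log n)$ oracle lower bound for general metrics. Their instances come from random regular graphs and leave trees open.

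The tree algorithm of [1] is adapted from work on inventory problems. Improving on [3, 7, 14], Bosman and Olver [2] gave $O(\log\log\min(N,T))$-approximations for both SJRP and IRP. Levi, Perakis and Zhang [11] record these as the best known bounds in 2026, and describe constant-factor approximability of each problem as a long-standing open question. To my knowledge, only constant-factor hardness was known, inherited from additive joint replenishment [15] and from metric TSP.

### New results

Iterated logarithms are understood to be at least 1.

**Theorem 1.** SJRP has a deterministic polynomial-time $O(\log\log\log T)$-approximation. SFL on tree metrics has a deterministic polynomial-time $O(\log\log\log n)$-approximation.

**Theorem 2.** There is $c>0$ such that no randomized algorithm making polynomially many value queries achieves ratio $c\log\log\log n$ with probability at least $1/2$, either for SJRP or for SFL on HSTs.

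**Theorem 3.** IRP is NP-hard to approximate within any constant factor. Moreover, there is $c>0$ such that IRP has no polynomial-time $c\log\log n$-approximation unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(2^{O(\log^2 n)})$.

Both inventory lower bounds hold with linear holding costs and one demand per item. Theorem 2 matches Theorem 1, and Theorem 3 matches [2]. Together with [5], Theorem 1 shows that the optimal ratio for SFL is exponentially smaller on trees than on general metrics.

### Sources of ideas

Paying for orders by truncating a Lovász extension comes from [2]. Replacing a time by a depth on a heavy path is inspired by private interior-point algorithms [8]. Hiding a solution among copies is standard [18, 5]. The IRP reduction combines a Lund–Yannakakis covering gadget [13], gluing in the style of Laakso spaces [9], and coarse differentiation as in [10].

Notation is local to each section.

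## 2. The triple-logarithmic algorithm

Let $C$ be a set of clients. For a monotone $f:2^C\to\mathbb R$ with $f(\emptyset)=0$ and a vector $y\ge0$, put
$$\hat f(y)=\int_0^\infty f(\{c:y_c>\theta\})\,d\theta .$$
This is linear in $f$, and monotone and positively homogeneous in $y$. Writing $\wedge$ for the coordinatewise minimum, every $\theta\ge0$ satisfies
$$\hat f(y)=\hat f(y\wedge\theta)+\hat f((y-\theta)_+).\tag{1}$$
If $f$ is a polymatroid, then $\hat f$ is subadditive [12]. We write $f(A\mid B)=f(A\cup B)-f(B)$.

A *fractional assignment* consists of vectors $z^0,\dots,z^{T-1}\ge0$ with $\sum_tz^t_c=1$ for every client $c$. The *window* of $c$ is the smallest interval containing $\{t:z_c^t>0\}$. A *rounding* assigns each client to a day in its window. We write $S_t$ for the set assigned to day $t$.

**Theorem 4.** From $z$ alone one can compute in polynomial time a rounding such that, for every polymatroid $f$,
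$$\sum_tf(S_t)\le O(\log\log\log T)\sum_t\hat f(z^t).$$

Call a sequence of polymatroids $f_0,\dots,f_{T-1}$ *increasing* if each $f_{t+1}-f_t$ is monotone, that is, if marginal costs are nondecreasing in time. We first round increasing sequences with loss $O(\log\log T)$. We then reduce a single polymatroid on $T$ days to an increasing sequence on $O(\log T)$ days.

### 2.1 Overflow

Fix an increasing sequence and let $\mathrm{LP}=\sum_t\hat f_t(z^t)$. Pad the horizon to $T=2^D\ge2$ by repeating the last function, and put $f_T=f_{T-1}$.

Consider the binary tree of dyadic intervals $v=[l_v,r_v)$. An internal node has midpoint $m_v$, left child $v0$ and right child $v1$. For a leaf put $m_v=l_v$. Define
$$z(v)=\sum_{t\in v}z^t,\qquad u^v=z(v)\wedge\tfrac12,\qquad H_v=\{c:z_c(v)>\tfrac12\}.$$
The nodes $v$ with $c\in H_v$ form a path from the root, the *heavy path* of $c$.

The *overflow* at a leaf is $o^v=z(v)-u^v$. At an internal node it is
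$$o^v=u^{v0}+u^{v1}-u^v=(u^{v0}+u^{v1}-\tfrac12)_+ .$$
By telescoping, $\sum_vo^v_c=\frac12$. If $o^v_c>0$, then $c\in H_v$ and $m_v$ lies in the window of $c$. For internal $v$, the latter holds because $c$ has mass in both children.

For an internal node, abbreviate $l_v,m_v,r_v$ to $l,m,r$, and put
$$\beta_v=f_l(H_{v0})+f_m(H_{v1})-f_l(H_{v0}\cup H_{v1})\ge0 .$$

**Lemma 5.** We have $\sum_v\hat f_{m_v}(o^v)\le\mathrm{LP}$ and $\sum_v\beta_v\le2\,\mathrm{LP}$.

*Proof.* Let $\psi_v=\hat f_{l_v}(u^v)$. Put $\gamma_v=\psi_{v0}+\psi_{v1}-\psi_v$ at internal nodes, and $\gamma_v=\hat f_t(z^t)-\psi_v=\hat f_t(o^v)$ at the leaf $v=\{t\}$. By telescoping, $\sum_v\gamma_v\le\mathrm{LP}$.

Let $v$ be internal and let $\delta=f_m-f_l$, a monotone function. Subadditivity, (1) and $o^v\le u^{v1}$ give
$$\psi_{v0}+\psi_{v1}\ge\hat f_l(u^{v0}+u^{v1})+\hat\delta(u^{v1})\ge\psi_v+\hat f_l(o^v)+\hat\delta(o^v).$$
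Thus $\gamma_v\ge\hat f_m(o^v)$, which proves the first bound.

Let $H=H_{v0}\cup H_{v1}$ and $g=f_l(\cdot\mid H)$. For $\theta<\frac12$, the level sets of $u^v,u^{v0},u^{v1}$ contain $H,H_{v0},H_{v1}$ respectively. Also $g\le f_l(\cdot\mid H_{v0})$ and $g\le f_m(\cdot\mid H_{v1})$. Hence
$$\psi_v=\tfrac12f_l(H)+\hat g(u^v),\quad \psi_{v0}\ge\tfrac12f_l(H_{v0})+\hat g(u^{v0}),\quad \psi_{v1}\ge\tfrac12f_m(H_{v1})+\hat g(u^{v1}).$$
Since $\hat g(u^v)\le\hat g(u^{v0})+\hat g(u^{v1})$, we get $\gamma_v\ge\beta_v/2$. ∎

### 2.2 Rounding an increasing sequence

**Lemma 6.** Let $d=\lceil\log_2(D+1)\rceil$. From $z$ alone one can compute in polynomial time a rounding with $\sum_tf_t(S_t)\le(72d+6)\mathrm{LP}$.

*Proof.* Put $\varepsilon=1/(12d)$. For $1\le s\le D$, let $2^{\nu(s)}$ be the largest power of 2 dividing $s$, and let $\theta_s=(d-1-\nu(s))\varepsilon\ge0$.

**Algorithm.** First, for every node $v$, serve $\{c:o_c^v\ge\frac16\}$ on day $m_v$. By Lemma 5 this costs at most $6\,\mathrm{LP}$.

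Then run the following top-down process twice, once with $b_w=l_w$ for all nodes $w$, and once with $b_w=r_w$. Start with $x^{\rm root}=0$. For a node $w$ of depth $s$ with parent $v$, set
$$y^w=\big(x^v+\mathbf 1[b_w=m_v]\,o^v\big)\big|_{H_w},\qquad x^w=y^w\wedge\theta_s .$$
Here the restriction sets coordinates outside $H_w$ to zero. Serve $F_w=\{c:y^w_c\ge\theta_s+\varepsilon\}$ on day $b_w$. A client served several times keeps any one of its days.

**Clients are served within their windows.** Suppose $c\in F_w$. Then $c$ received positive overflow at some node $w'\supseteq w$, so $b_{w'}$ lies in its window. Also $c$ has mass at some $t\in w$. The day $b_w$ lies between $t$ and $b_{w'}$.

**Every client is served.** Suppose $c$ is never served, and its heavy path ends at depth $e$. Its overflow at the last node is below $\frac16$. Its overflow at each earlier node is added in exactly one of the two runs. So in some run it receives more than $\frac16=2d\varepsilon$ in total.

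Follow its coordinate down the heavy path in that run. Each truncation loses less than $\varepsilon$. Suppose a positive loss occurs at depth $s$, and let $s'=s+2^{\nu(s)}$. Thresholds strictly between $s$ and $s'$ exceed $\theta_s$, so the coordinate stays at least $\theta_s$. If $s'\le e$, then $\theta_{s'}\le\theta_s-\varepsilon$, and $c$ would be served at depth $s'$.

Hence $s\le e<s+2^{\nu(s)}$. For each value of $\nu(s)$, at most one $s$ satisfies this, so there are at most $d$ losses. The final coordinate is below $d\varepsilon$. The total received is therefore below $2d\varepsilon$, a contradiction.

**Cost.** We claim that for internal $v$ and sets $A_i\subseteq H_{vi}$,
$$f_{b_{v0}}(A_0)+f_{b_{v1}}(A_1)-f_{b_v}(A_0\cup A_1)\le\beta_v.\tag{2}$$
In the run with $b=l$, the left side equals
$$J(A_0,A_1):=f_m(A_1)-f_l(A_1\mid A_0)=(f_m-f_l)(A_1)+f_l(A_0)-f_l(A_0\mid A_1).$$
The two expressions show that $J$ is nondecreasing in each argument. So it is at most $J(H_{v0},H_{v1})=\beta_v$. In the run with $b=r$, the left side equals
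$$f_m(A_0)-f_r(A_0\mid A_1)\le f_m(A_0)-f_m(A_0\mid A_1)=f_m(A_1)-f_m(A_1\mid A_0)\le J(A_0,A_1).$$
This proves (2).

Integrate (2) over the level sets of $x^v\le1$ and use subadditivity. Exactly one child $w$ has $b_w=m_v$, so
$$\sum_{w\in\{v0,v1\}}\hat f_{b_w}(y^w)\le\hat f_{b_v}(x^v)+\beta_v+\hat f_{m_v}(o^v).$$
By (1), $\hat f_{b_w}(y^w)\ge\hat f_{b_w}(x^w)+\varepsilon f_{b_w}(F_w)$. Summing over the tree and using Lemma 5 gives $\varepsilon\sum_wf_{b_w}(F_w)\le3\,\mathrm{LP}$. The two runs together cost at most $72d\cdot\mathrm{LP}$. ∎

### 2.3 Proof of Theorem 4

Use Section 2.1 with all $f_t=f$. Extend each heavy path arbitrarily to a leaf, and let $C_v$ be the set of clients whose extended path contains $v$. For $0\le s\le D$ define
$$f'_s(S)=\sum_{\operatorname{depth}(v)=s}f(S\cap C_v),\qquad z'^s=2\sum_{\operatorname{depth}(v)=s}o^v .$$
The sets $C_v$ shrink along paths, so by submodularity the sequence $(f'_s)$ is increasing. The vectors $z'^s$ form a fractional assignment to depths. By Lemma 5,
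$$\sum_s\hat f'_s(z'^s)=2\sum_v\hat f(o^v)\le2\,\mathrm{LP}.$$

Apply Lemma 6 to this instance, whose horizon is $D+1$. Each client receives a depth in its $z'$-window, and hence a node of its heavy path. If $A_v$ is the set of clients receiving $v$, then $\sum_vf(A_v)\le O(\log\log D)\mathrm{LP}$.

Let $c\in A_v$. Then $o_c^{v'}>0$ for some $v'\supseteq v$. The original window of $c$ contains $m_{v'}$ and meets $v$, so it contains one of $l_v,m_v,r_v$. Assign $c$ to such a day. Each $A_v$ is split among at most three days, which loses a factor of at most 3. ∎

### 2.4 Proof of Theorem 1

In both problems, minimize $\sum_t\hat f(z^t)$ plus the fractional holding or connection cost. This standard relaxation can be solved in polynomial time [1, 3].

**SJRP.** The clients are the demands, and a set of demands costs $f$ of its set of items. As in [14], restrict each demand to the days from its fractional median to its due date, and renormalize. This at most doubles each $z^t$. Every remaining day has holding cost at most twice the demand's fractional holding cost. Apply Theorem 4.

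**SFL on trees.** Let $R_c$ be twice the fractional connection cost of $c$. Restrict $c$ to its ball of radius $R_c$ and renormalize, again losing a factor of at most 2.

For $a\in\{0,\frac13\}$, the intervals $2^i([j,j+1)+(-1)^ia)$ with $i,j\in\mathbb Z$ form a laminar family. At scale $2^i$, endpoints of the two families are at least $2^i/3$ apart. So any interval of length $\lambda>0$ lies in a member of one of the families of length at most $6\lambda$.

Root the tree, regard its edges as segments, and let $\delta$ be the distance from the root. For each $a$, the components of the sets $\delta^{-1}(I)$, with $I$ in the family, are laminar, and remain so when single points are added. A component of $\delta^{-1}(I)$ has diameter at most $2|I|$. Hence the ball of $c$ lies in a member of one of these two families of diameter at most $24R_c$.

Split the clients into two classes accordingly. For each class, order the facilities so that its clients' sets become intervals. Move all mass rightwards to the nearest right endpoint of such an interval. This keeps each client's mass in its interval, does not increase $\sum_t\hat f(z^t)$, and leaves at most $n$ facilities in use. Theorem 4 now applies with $T\le n$. ∎

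## 3. Prefix instances

Both lower bounds use the following form. A *prefix instance* has $N$ items and a monotone subadditive cost $f$. Its days are the strings in $\Sigma^L$, where $|\Sigma|\ge2$. The window of each item consists of all strings with a given prefix. A *schedule* assigns each item to a day in its window and costs $\sum_tf(S_t)$.

**Lemma 7.** Let $U\ge2$ be an integer. Without evaluating $f$, a prefix instance can be converted into either of the following:

- an inventory instance with linear holding costs and one demand per item;
- if $f$ is a polymatroid, an SFL instance on an HST.

The new instance has size $(UN|\Sigma|)^{O(L)}$. A schedule of cost $W$ gives a solution of cost at most $W+1$. A solution of cost $W<U$ gives a schedule of cost at most $W$.

*Proof.* **Inventory.** Let $\Sigma=\{0,\dots,|\Sigma|-1\}$ and $B=4UN|\Sigma|$. Place the string $t$ at time $1+\sum_{i=1}^Lt_iB^{L+1-i}$. A window with prefix length $j$ spans less than $\lambda_j=2|\Sigma|B^{L-j}$ time units. Every earlier string precedes it by at least $UN\lambda_j$.

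Give the item a demand of size $1/(N\lambda_j)$, due at the last string of its window. Serving it within the window has holding cost at most $1/N$. In a solution of cost below $U$, it is served after all strings that precede its window. Delaying every order to the first string at or after it therefore yields a schedule.

**SFL.** Put a facility at each string. Distinct strings whose longest common prefix has length $j$ are at distance $(UN)^{-j}/N$. This is an HST metric. Replace an item of prefix length $j$ by $(UN)^j$ twin clients located at one string of its window. A set of clients costs $f$ of its set of items.

Serving all twins within the window has connection cost at most $1/N$. Serving all of them outside it costs at least $U$. So in a solution of cost below $U$, each item can follow a twin that is served within the window. ∎

## 4. The oracle lower bound

### 4.1 A gap instance

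Let $k$ be large, $m=8k$, and $L=m\cdot16^{2^m}$. For $0\le s\le2^m$ put $\ell_s=L/16^s$. A *block of scale $s$* is an integer interval $(j\ell_s,(j+1)\ell_s]\subseteq(0,L]$. Write $e(w)$ for the right endpoint of a block $w$. There are at most $L$ blocks, and each has size at least $m$. A *chain* is a sequence of blocks $A=(w_1\supsetneq\dots\supsetneq w_k)$.

Choose $a\in\{1,\dots,L\}$, $\omega\in\{0,1\}^m$ and $x\in\{0,1\}^L$ uniformly and independently. Define
$$s_1=0,\qquad\sigma_i=s_i+2^{m-i},\qquad s_{i+1}=\begin{cases}s_i+1&\text{if }\omega_i=0,\\ \sigma_i&\text{if }\omega_i=1.\end{cases}$$
Summing a geometric series shows that, for $i<i'\le m$,
$$s_{i'}<\sigma_i\ \text{ if }\omega_i=0,\qquad s_{i'}\ge\sigma_i\ \text{ if }\omega_i=1.\tag{3}$$
For $i\le m$, let $v_i$ be the block of scale $s_i$ containing $a$. A chain is *compatible* with $(a,\omega)$ if each of its blocks $w$ either is one of $v_1,\dots,v_m$ or has $e(w)<a$.

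The instance is as follows.

- The days are $\{0,1\}^L$.
- A *client* is a pair $(A,p)$, where $A$ is a chain and $p\in\{0,1\}^{e(w_1)}$. Its window is given by the prefix $p_{\le e(w_k)}$.
- This client has $k$ *slots* $(w_j,p_{\le e(w_j)})$. The day of a slot is its string padded with zeros, and it lies in the client's window.
- The *group* $E=E(a,\omega,x)$ consists of the clients $(A,p)$ such that $A$ is compatible with $(a,\omega)$ and $p$ agrees with $x$ in all its positions after $a$. Its weight is $\alpha_E=2^{-a}\Pr(a,\omega,x)$.

There are at most $4^L$ each of clients, slots and groups.

**Lemma 8.** Let $\operatorname{slots}(E)$ be the number of distinct slots of clients in $E$. Given an assignment of clients to days in their windows, let $\operatorname{days}(E)$ be the number of distinct days used by $E$. Then
$$\sum_E\alpha_E\operatorname{slots}(E)\le9k,\qquad\sum_E\alpha_E\operatorname{days}(E)\ge k .$$

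*Proof.* In a group, each $v_i$ accounts for at most $2^a$ slots. A block with $e(w)<a$ accounts for at most $2^{e(w)}$. So the first sum is at most
$$m+\frac1L\sum_w\sum_{a>e(w)}2^{e(w)-a}\le m+1\le9k .$$

For the second sum, let $y_x(A)$ be the length of the longest common prefix of $x$ and the day assigned to $(A,x_{\le e(w_1)})$. Then $y_x(A)\ge e(w_k)$. Let $Z(a,\omega,x)$ be the number of distinct values $y_x(A)\ge a$ over compatible chains $A$.

The group $E(a,\omega,x)$ uses at least $Z(a,\omega,x)$ days beginning with $x_{\le a}$, and the group does not depend on $x_{\le a}$. Summing over the $2^a$ prefixes shows that the second sum is at least $\mathbb EZ$. It remains to prove $\mathbb EZ\ge k$.

Fix $x$ and write $y=y_x$. Call $A$ *tame* if $y(A)\le e(w_1)+2|w_1|$. For tame $A$, let $j(A)$ be the last index $j$ with $y(A)\le e(w_j)+2|w_j|$. If $j(A)<k$, call $w_{j(A)+1}$ the *successor* of $A$. Say that a tame chain *stops at $i$* if $w_{j(A)}=v_i$ and all its earlier blocks are among $v_1,\dots,v_{i-1}$.

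Condition on $\omega_1,\dots,\omega_{i-1}$ and $v_i$. This determines $\sigma_i$ and the chains that stop at $i$. It leaves $a$ uniform in $v_i$, and $\omega_i$ an independent fair bit. Define two subsets of $v_i$.

- $B_i=v_i$ if some chain without a successor stops at $i$. Otherwise $B_i$ is the union of the successors of scale less than $\sigma_i$ of chains that stop at $i$.
- $G_i$ is the set of $a'\in v_i$ for which some chain $A$ stopping at $i$ has $y(A)\ge a'+3\ell_{\sigma_i}$, and has either no successor or a successor $w$ with $e(w)<a'$.

We claim that
$$|B_i|\le2|G_i|+|v_i|/16.\tag{4}$$
If a chain without a successor stops at $i$, it has $y(A)\ge e(v_i)$. Then $|G_i|\ge\frac{13}{16}|v_i|$ and (4) holds.

Otherwise, let $w$ be one of the successors forming $B_i$. If $e(w)=e(v_i)$, then $w$ lies in the last sixteenth of $v_i$. If not, the shifted block $w+|w|$ lies in $v_i$. It also lies in $G_i$, because $y(A)>e(w)+2|w|$ and $|w|\ge16\ell_{\sigma_i}$. So $w$ is covered if we extend each maximal interval of $G_i$ to the left by its own length. This proves (4).

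Call $i$ *paid* if $\omega_i=1$ and $a\in G_i$. Call it *safe* if $\omega_i=0$ and $a\notin B_i$. By (4),
$$2\Pr[i\text{ is paid}]+\Pr[i\text{ is safe}]\ge\tfrac{15}{32}.\tag{5}$$

A paid index $i$ gives a compatible chain with $y(A)\in[a+3\ell_{\sigma_i},\,a+3\ell_{s_i})$. By (3), these ranges are disjoint for different paid indices. So $Z$ is at least the number of paid indices.

Suppose there are $k$ safe indices and their blocks $v_i$ form a tame chain. This chain stops at one of these indices, say $i$. It either has no successor, or by (3) its successor has scale less than $\sigma_i$ and contains $a$. In both cases $a\in B_i$, a contradiction. So there are fewer than $k$ safe indices, unless some chain formed from $v_1,\dots,v_m$ is not tame.

Now average over $x$. The day assigned to $(A,x_{\le e(w_1)})$ does not depend on later bits of $x$. So a fixed chain fails to be tame with probability at most $2^{-2m}$. Given $(a,\omega)$, at most $2^m$ chains are formed from the $v_i$. The expected number of safe indices is therefore at most $k+m2^{-m}$. Summing (5) over $i$ gives
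$$2\,\mathbb EZ\ge\tfrac{15}{4}k-k-m2^{-m}\ge2k.\qquad∎$$

### 4.2 Proof of Theorem 2

Replace each client by $M=2^L$ items with the same window. Independently give each item a hidden, uniformly random slot of its client. For a set $S$ of items, let $\mu_E(S)$ be $1/M$ times the number of its items whose client is in $E$. Let $\mu_{E,\tau}(S)$ count in the same way only those with hidden slot $\tau$. Define the polymatroids
$$f^0(S)=\sum_E\alpha_E\min\{1,\mu_E(S)\},\qquad f^1(S)=\sum_E\alpha_E\min\Big\{1,\sum_\tau\min\{2/k,\mu_{E,\tau}(S)\}\Big\}.$$

Under $f^1$, send every item to the day of its hidden slot. By subadditivity and Lemma 8, this costs at most $(2/k)\cdot9k=18$.

Under $f^0$, every schedule $(S_t)$ costs at least $k$. Indeed, let each client follow one of its items, chosen uniformly. Then $E$ uses day $t$ with probability at most $\min\{1,\mu_E(S_t)\}$, and Lemma 8 applies.

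Fix $S$ and $E$. Let $S'$ consist of $M$ items of $S$ whose clients are in $E$, or all such items if there are fewer. Each $\mu_{E,\tau}(S')$ has mean at most $1/k$. By Hoeffding's inequality, it exceeds $2/k$ with probability at most $e^{-2M/k^2}$. If none exceeds $2/k$, the $E$-terms of $f^0$ and $f^1$ agree on $S'$, and hence on $S$. A union bound over groups and slots gives, for large $k$,
$$\Pr[f^0(S)\ne f^1(S)]\le16^Le^{-2M/k^2}\le e^{-\sqrt M}.$$

Apply Lemma 7 with $U=k$. The resulting instances have size $2^{O(L^2)}$, so $k=\Omega(\log\log\log n)$. The optimum is at most 19 under $f^1$ and at least $k$ under $f^0$.

Run an algorithm with polynomially many queries against $f^0$. Its queries and the sets in its output are independent of the hidden slots, and there are $2^{O(L^2)}$ of them. With probability $1-o(1)$, $f^1$ agrees with $f^0$ on all of them. In that event the algorithm behaves identically against $f^1$ and returns a solution of cost at least $k$. By averaging, some fixed $f^1$ forces ratio at least $k/19$ with probability $1-o(1)$. ∎

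## 5. Hardness of inventory routing

We build a graph from long paths. At each of many scales, the paths meet in a pattern that encodes a covering problem. In a YES instance, one small family of paths solves the covering problem at every scale. A tour may switch between paths, but switching makes it bend in an auxiliary Euclidean space. The bending over all scales is bounded in terms of the tour length, so at some scale switching gives almost no help.

### 5.1 Label cover

**Fact 9.** There is $\gamma>0$ such that, for every $\ell\ge1$, a SAT instance of size $n_0$ can be mapped in time $n_0^{O(\ell)}$ to the following data:

- a $\Delta$-regular bipartite graph on a vertex set $V$, where $\Delta=10^\ell$;
- for every edge $e=u_0u_1$, maps $\pi_{e,0},\pi_{e,1}:[q]\to[q]$ with the same image, where $q=6^\ell$.

A labeling $a:V\to[q]$ satisfies $e$ if $\pi_{e,0}(a(u_0))=\pi_{e,1}(a(u_1))$. In the YES case there are $q$ labelings, each satisfying every edge, that together use each label exactly once at each vertex. In the NO case no labeling satisfies more than a $2^{-\gamma\ell}$ fraction of the edges.

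This is the $\ell$-fold parallel repetition [16] of the edge–vertex game for 3-colouring 5-regular graphs [6]. The soundness and the $6^\ell$ labelings are stated in [4, Section 2]. To obtain our form, take $2^\ell$ copies of each vertex-side label, $2^\ell$ copies of each edge query and $5^\ell$ copies of each vertex query, and join all copies of adjacent queries. Copying does not change the value of the game.

Fix a large integer $r$ and choose $\ell=O(\log r)$ with $2^{-\gamma\ell}<1/(7000r^2)$. Put
$$K=\lceil4q^2e^{12r}\rceil,\qquad M=\Delta K^2,\qquad Q=M+1,\qquad D=Q^8,\qquad L=Q^D .$$
Decompose the graph into $\Delta$ perfect matchings, and assign each matching to $K^2$ of the *layers* $1,\dots,M$.

Every integer *height* $0<h<L$ can be written uniquely as $h=bQ^{j+1}+pQ^j$ with $1\le p\le M$. We call $j$ its *level* and $p$ its *layer*. The level-$j$ heights with a given $b$ form the *slab* $(j,b)$.

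### 5.2 Lines and junctions

Consider the torus $(\mathbb Z/Q^2L\mathbb Z)^{[M]\times\mathbb Z_K}$. Its coordinates form $M$ blocks of size $K$. Let $G$ be the group of maps $g(x)=c+\rho x$, where $c$ is a point of the torus and $\rho$ shifts each block cyclically by its own amount.

Let $\mathbf v_0$ be the 0/1 vector with ones at the coordinates $(p,0)$, $p\in[M]$. We regard $g$ as a *line*. Its *velocity* is the integer vector $\mathbf v(g)=\rho\mathbf v_0$, and its *position at height $h$* is $g(h\mathbf v_0)=c+h\mathbf v(g)$.

Let $h$ have layer $p$. A *fan at $h$* is a set of $K$ lines that have the same position at $h$ and whose velocities agree outside block $p$. The fans at $h$ partition $G$.

A *strand* is an element of $\Lambda=V\times[q]\times G$. For each height $h$ and each fan $F$ at $h$, choose uniformly and independently
$$g_{i,a}\in F\quad(i\in\{0,1\},\ a\in[q]),\qquad y:[q]\to\{0,1\}.$$
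If the $2q$ lines are distinct, then for each edge $e=u_0u_1$ in the matching of the layer of $h$, create the *junction*
$$\{(u_i,a,g_{i,a}):\ y(\pi_{e,i}(a))=i\}\subseteq\Lambda$$
at height $h$. Junctions are nonempty, and those at one height are disjoint. They have two further properties.

**(J1)** The strands of a junction at height $h$ have the same position at $h$. Their velocities are distinct, and agree outside the block indexed by the layer of $h$.

**(J2)** In the YES case, colour each pair $(u,a)$ by the index in $\mathbb Z_q$ of the labeling that gives $u$ the label $a$. Then every junction contains a strand of every colour.

**Lemma 10.** There is an event of probability at least $1/2$, defined in terms of $r$ and the random choices only, on which the following holds. In the NO case, every $A\subseteq\Lambda$ that meets all junctions of some slab has $|A|>r|\Lambda|/(4q)$.

*Proof.* A *configuration* consists of a slab, a matching index, two maps $\pi_0,\pi_1:[q]\to[q]$, and lists $X_0(g),X_1(g)\subseteq[q]$ for all $g\in G$. The *size* of $g$ is $|X_0(g)|+|X_1(g)|$. Call $g$ *consistent* if $\pi_0(X_0(g))\cap\pi_1(X_1(g))\ne\emptyset$. The configuration is *bad* if the average size is at most $r$ and less than $1/12$ of the lines are consistent.

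Consider the $K^2$ heights of the slab that belong to the matching. A fan at such a height is a *witness* if its $2q$ chosen lines are distinct and
$$a\notin X_i(g_{i,a})\quad\text{whenever }y(\pi_i(a))=i.\tag{6}$$
Our event is that every bad configuration has a witness.

Fix a bad configuration. By Markov's inequality, at each height at least half of the fans have average size at most $4r$ and less than $1/3$ of their lines consistent. For such a fan $F$, put
$$\phi_{i,a}=\Pr_{g\in F}[a\in X_i(g)],\qquad\mu_\beta=\sum_{(i,a):\,\pi_i(a)=\beta}\phi_{i,a}.$$
The probability of (6) is
$$\prod_{\beta\in[q]}\ \frac12\sum_{i=0}^1\ \prod_{a:\,\pi_i(a)=\beta}(1-\phi_{i,a}).$$

If $\mu_\beta\le1$, the factor for $\beta$ is at least $1-\mu_\beta/2\ge e^{-\mu_\beta}$. Suppose $\mu_\beta>1$. For at least one side $i$, all $\phi_{i,a}$ in this factor are at most $2/3$, since otherwise more than a third of $F$ would be consistent. Using $1-t\ge e^{-2t}$ on $[0,2/3]$, the factor is at least $\frac12e^{-2\mu_\beta}\ge e^{-3\mu_\beta}$.

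So (6) has probability at least $e^{-12r}\ge4q^2/K$. The chosen lines fail to be distinct with probability at most $2q^2/K$. Thus $F$ is a witness with probability at least $2q^2/K$.

There are at least $K^2|G|/(2K)$ such fans, with independent choices. So there is no witness with probability at most $e^{-q^2|G|}$. The number of configurations is at most $L\Delta q^{2q}4^{q|G|}\le e^{3q|G|}$. Since $q\ge6$, our event has probability at least $1/2$.

Assume the event. Suppose $A$ meets all junctions of a slab and $|A|\le r|V||G|/4$. Put $X_u(g)=\{a:(u,a,g)\in A\}$. Each edge defines a configuration. It has no witness, because a witness gives a junction missed by $A$. So it is not bad.

By regularity and Markov's inequality, at least half of the edges have average size at most $r$. For each of these edges, at least $\frac1{12}-\frac1{24}$ of the lines are consistent and have size at most $24r$. Choose $g$ uniformly, and label each $u$ uniformly from $X_u(g)$, or arbitrarily if this list is empty. The expected fraction of satisfied edges is at least
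$$\frac12\cdot\frac1{24}\cdot\frac1{(12r)^2}>\frac1{7000r^2}.$$
This is impossible in the NO case. ∎

### 5.3 The instance

For each $P=(P_0,\dots,P_{D-1})\in\Lambda^D$, take a path of $L$ unit edges with vertices $(P,h)$, $0\le h\le L$. Write $P_j=(u_j,a_j,t_j)$, and define the *level-$j$ strand* of $P$ by
$$\lambda_j(P)=(u_j,\ a_j,\ t_jt_{j+1}\cdots t_{D-1}).$$
It does not depend on $P_0,\dots,P_{j-1}$. When the other coordinates are fixed, $P_j\mapsto\lambda_j(P)$ is a bijection onto $\Lambda$.

Identify all vertices $(P,0)$ to form the depot. A *level-$j$ cell* is a slab $(j,b)$ together with values of $(P_i)_{i\ne j}$. For each cell, and each junction $J$ at a height $h$ of its slab, identify the vertices $(P,h)$ such that $P$ has the given coordinates and $\lambda_j(P)\in J$. The resulting vertex is a *level-$j$ item*.

The days are $\Lambda^D$. The window of this item is given by the prefix $(P_0,\dots,P_{j-1})$. Distances are shortest-path distances in the resulting graph, and $f$ is the tour cost. This defines a prefix instance. Put $W_0=L|\Lambda|^D/q$.

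**Lemma 11.** In the YES case there is a schedule of cost at most $2W_0$.

*Proof.* Select the paths $P$ for which the colours of $(u_0,a_0),\dots,(u_{D-1},a_{D-1})$ sum to zero in $\mathbb Z_q$. These are a $1/q$ fraction of all paths. On each selected day $P$, travel up the path $P$ and back. By (J2), every item lies on a selected path $P$, and the day $P$ is in its window. ∎

### 5.4 Soundness

**Lemma 12.** In the NO case, on the event of Lemma 10, every schedule costs more than $rW_0/16$.

*Proof.* Represent the tours as closed walks from the depot, of total length $W$.

**Vectors and positions.** An upward step along an edge of $P$ is given the vector $(1,\mathbf v(t_0\cdots t_{D-1}))\in\mathbb Z^{1+MK}$, and a downward step its negative. These vectors have Euclidean norm $\sqrt Q$. For a subwalk $\xi$, let $\operatorname{vec}(\xi)$ be the sum over its steps.

Give each non-depot vertex $(P,h)$ the position $t_0\cdots t_{D-1}(h\mathbf v_0)$. By (J1), this respects the identifications. If $\xi$ avoids the depot, then the last $MK$ coordinates of $\operatorname{vec}(\xi)$ are congruent modulo $Q^2L$ to the difference of the positions of its ends.

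**Choosing a level.** For $0\le j\le D$, cut the walks at every visit to a height divisible by $Q^j$. Call the parts *$j$-pieces*. A piece is *crossing* if its ends have different heights. Define
$$\Phi_j=\sum_{j\text{-pieces }\xi}\|\operatorname{vec}(\xi)\|,\qquad Y_j=Q^j\cdot\#\{\text{crossing }j\text{-pieces}\}.$$
By the triangle inequality, every $(j+1)$-piece makes a nonnegative contribution to both $\Phi_j-\Phi_{j+1}$ and $Y_j-Y_{j+1}$. We have $\Phi_0+Y_0=(\sqrt Q+1)W\le QW$ and $D=Q^8$. So there is a level $j<D$ with
$$(\Phi_j-\Phi_{j+1})+(Y_j-Y_{j+1})\le W/Q^7.\tag{7}$$
Fix this $j$. From now on, items, cells and strands are those of level $j$.

**Structure of a piece.** Let $\xi$ be a $(j+1)$-piece of the walk on day $\tau$. Say that $\xi$ *serves* an item if it visits the item and $\tau$ is in the item's window.

The interior vertices of $\xi$ have level at most $j$, so all its edges have the same coordinates $(P_i)_{i>j}$. For any item it serves, the coordinates $(P_i)_{i<j}$ are determined by $\tau$. Hence all items served by $\xi$ lie in one cell. Let $\kappa(\xi)$ be the least number of strands that meet the junctions of all these items.

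There are $|\Lambda|^{D-1}L/Q^{j+1}$ cells, and every item is served. So Lemma 10 gives
$$\sum_\xi\kappa(\xi)>\frac{rW_0}{4Q^{j+1}}.\tag{8}$$

The strand $\lambda_j$ is constant along each $j$-piece. Between two consecutive crossing $j$-pieces of $\xi$, all cut points have the same level-$j$ height. The strands of these two pieces and of those between them are all equal, or all lie in one junction at that height. So at most one item is served there, and its junction contains the strands of both crossing pieces. Every visit of $\xi$ to a level-$j$ height occurs in such a stretch. In particular $\kappa(\xi)\le c(\xi)$, where $c(\xi)$ is the number of crossing $j$-pieces in $\xi$.

Call $\xi$ *direct* if it is crossing and $c(\xi)=Q$. We bound the sum in (8) in four cases.

**(a) Pieces that are not direct.** If $\xi$ is not crossing, it contributes $Q^jc(\xi)$ to $Y_j-Y_{j+1}$. Otherwise it contributes $Q^j(c(\xi)-Q)$, and $c(\xi)\ge Q+2$ by parity. In either case the contribution is at least $Q^{j-1}c(\xi)$. These pieces have total $\kappa$ at most $Q^{1-j}(Y_j-Y_{j+1})$.

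**(b) Direct pieces of length at least $Q^{j+2}$.** Each has $\kappa\le Q$, so their total is at most $W/Q^{j+1}$.

**(c) Direct pieces with $\kappa\le2$.** Each has length at least $Q^{j+1}$, so their total is at most $2W/Q^{j+1}$.

**(d) Direct pieces of length below $Q^{j+2}$ with $\kappa\ge3$.** We show that each contributes at least $Q^{j-5}$ to $\Phi_j-\Phi_{j+1}$.

Orient $\xi$ upwards. Let $g_0,\dots,g_{Q-1}$ be the lines of the strands of its crossing $j$-pieces. By (J1), $g_{p-1}$ and $g_p$ have the same position at layer $p$, and their velocities can differ only in block $p$.

Let $p_1<p_2<p_3$ be layers at which $\xi$ serves items, with $p_1$ the first such layer and $p_3$ the last. The strand changes at some layer $p$ with $p_1<p<p_3$, since otherwise $\kappa(\xi)=1$. By (J1), some coordinate in block $p$ of $\mathbf v(g_i)$ then equals 0 for all $i<p$ and 1 for all $i\ge p$. Put
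$$x=\sum_{p_1\le i<p_2}(1,\mathbf v(g_i)),\qquad x'=\sum_{p_2\le i<p_3}(1,\mathbf v(g_i)).$$
The ratio of that coordinate to the first coordinate is strictly smaller in $x$ than in $x'$. So $x$ and $x'$ are non-parallel integer vectors, and $\|x\|^2\|x'\|^2-\langle x,x'\rangle^2\ge1$. Since $\|x\|+\|x'\|\le Q^{3/2}$,
$$\|x\|+\|x'\|-\|x+x'\|\ \ge\ \frac{\|x\|\|x'\|-\langle x,x'\rangle}{\|x\|+\|x'\|}\ \ge\ \frac1{2\|x\|\|x'\|(\|x\|+\|x'\|)}\ \ge\ Q^{-5}.\tag{9}$$

The positions of the three items are obtained from the positions of $g_{p_1},g_{p_2},g_{p_3}$ at their layers by applying one map $t_0\cdots t_{j-1}$, which is determined by $\tau$. Let $\rho$ be its coordinate permutation, extended to fix the height coordinate.

The two subwalks between visits to these items therefore have vectors congruent to $Q^j\rho x$ and $Q^j\rho x'$ modulo $Q^2L$. All coordinates involved have absolute value below $Q^{j+2}\le QL$, so these congruences are equalities. Both subwalks are unions of $j$-pieces. By (9) and the triangle inequality, $\xi$ contributes at least $Q^{j-5}$ to $\Phi_j-\Phi_{j+1}$. As $\kappa(\xi)\le Q$, the pieces in this case have total $\kappa$ at most $Q^{6-j}(\Phi_j-\Phi_{j+1})$.

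Adding the four cases and using (7) gives $\sum_\xi\kappa(\xi)\le4W/Q^{j+1}$. Comparing with (8) yields $W>rW_0/16$. ∎

### 5.5 Proof of Theorem 3

Apply Lemma 7 with $U=rW_0$. The resulting IRP instance has optimum at most $2W_0+1\le3W_0$ in the YES case. In the NO case, on the event of Lemma 10, its optimum exceeds $rW_0/16$. The gap is at least $r/48$.

We have $Q,D=2^{O(r)}$ and $|G|=K^M(Q^2L)^{MK}=2^{2^{O(r)}}$. So the instance has size, and can be built in time, $n_0^{2^{O(r)}}$.

For constant $r$, the event of Lemma 10 concerns finitely many random choices and does not depend on the SAT instance. Fixing a good outcome makes the reduction deterministic and polynomial. This proves NP-hardness for every constant factor.

Now take $r=\lfloor c'\log\log n_0\rfloor$ with $c'>0$ small. The instance has size $n\le2^{\log^2n_0}$, and the gap is $\Omega(\log\log n)$. A $c\log\log n$-approximation with $c$ small enough therefore gives a $2^{O(\log^2n_0)}$-time test for SAT. The test always accepts satisfiable formulas, and rejects unsatisfiable ones with probability at least $1/2$. A rejection certifies unsatisfiability. For satisfiable formulas, amplification and self-reducibility find a satisfying assignment, which can be checked. Hence $\mathrm{NP}\subseteq\mathrm{ZPTIME}(2^{O(\log^2n)})$. ∎
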